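# Counting Contingency Tables to High Accuracy: Matching Bounds for Few Rows and for n-Fold Integer Programs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Counting contingency tables with given margins is #P-complete, even with two rows. For a fixed number of rows the count can be approximated to relative error $\varepsilon$. The known schemes take time growing as a fixed power of $1/\varepsilon$, whereas #P-hardness excludes only powers of $\log(1/\varepsilon)$. We close this gap. For inputs of $L$ bits we give a deterministic algorithm with running time
$$L^{O(1)}\,2^{O(\sqrt{\log(1/\varepsilon)})}.$$
Under the exponential time hypothesis (ETH), this dependence on $\varepsilon$ is optimal up to the constant in the exponent, already for two rows. Thus order $\log^2L$ bits of accuracy, and no more, are available in polynomial time. The same bounds hold for tables with cell bounds, for multiway tables with one long side, and for the volume of a cube cut by a halfspace. More generally, for every fixed block structure, counting the solutions of an $n$-fold integer program is either exactly solvable in polynomial time or has this dependence on $\varepsilon$.

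## 1 Introduction

A contingency table is a matrix of nonnegative integers with prescribed row and column sums. Given $m$ row sums and $n$ column sums in binary, let $Z$ denote the number of such tables. This number normalizes the conditional volume test of Diaconis and Efron (1985), and it is a standard benchmark in approximate counting. Computing it is #P-complete even for $m=2$ (Dyer et al., 1997). One therefore asks for an *$\varepsilon$-approximation*, that is, a number $\widehat Z$ with
$$|\widehat Z-Z|\le\varepsilon Z .$$

For fixed $m$, this can be done in time polynomial in the input length $L$ and in $1/\varepsilon$. Time polynomial in $L$ and $\log(1/\varepsilon)$ would give an exact algorithm. We study where the true dependence on $\varepsilon$ lies between these two extremes. To our knowledge, this has been open even for two rows.

**Difficulties.** Sampling and rounding both lose a power of $1/\varepsilon$. A higher-order method needs smoothness, but $Z$ is a piecewise polynomial function of the margins with exponentially many pieces. The margins may also live on exponentially different scales. Finally, $Z$ may be exponentially smaller than the number of matrices with the right column sums, so an additive error bound is not enough.

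### 1.1 Related Literature

Randomized schemes were given for two rows by Dyer and Greenhill (2000), and for any fixed $m$ by Cryan and Dyer (2003) and Dyer (2003). Dyer's scheme combines a rounded dynamic program with order $\varepsilon^{-2}$ samples. Cryan et al. (2010) allowed cell bounds. OpenAI (2026) recently gave a randomized scheme in which both dimensions may vary. On the deterministic side, Gopalan et al. (2010) obtained time $(n^{O(m)}(\log N)/\varepsilon)^m$, where $N$ is the largest row sum. Alon and Halman (2021) gave a faster scheme for two rows.

The volume of a cube cut by a halfspace is also #P-hard (Dyer and Frieze, 1988). Ando and Kijima (2016) approximate it in time $O(n^3/\varepsilon)$, and Gunluk (2026) treats more general truncations. All of these bounds contain a fixed positive power of $1/\varepsilon$.

Tables with few rows are instances of $n$-fold integer programs, for which optimization takes polynomial time (De Loera et al., 2008). Exact counting is polynomial in fixed dimension (Barvinok, 1994), but #P-complete for three-way tables with two fixed sides and binary margins (De Loera and Onn, 2004).

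We use several earlier ideas. Separating large columns from small ones goes back to Cryan and Dyer (2003), and counting rounded solutions by dynamic programming to Dyer (2003). Storing moments in each cell of a mesh is familiar from fast multipole methods (Greengard and Rokhlin, 1987). Our exact subroutine is the classical carry automaton for linear equations (Boudet and Comon, 1996); see Dadush et al. (2026) for a related counting algorithm. Our lower bound uses the inclusion–exclusion formula of Dyer and Frieze (1988).

### 1.2 Our Contributions

Our contributions concern (i) *counting*, (ii) *volumes*, and (iii) *optimality*.

**Counting in time subpolynomial in $1/\varepsilon$.** For each integer $K\ge1$, we compute an estimator with relative error $2^{-K^2}$ in time $2^{O(K)}L^{O(1)}$ (Theorem 3.3). We count $O(K)$ wide columns exactly, and summarize the others by moments on a mesh. The remaining error is a product of $K$ factors of size about $2^{-K}$, each supplied by a different wide column. The result holds for every fixed $n$-fold structure, with no condition on the margins or bounds.

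**Volumes.** The same running time suffices for the volumes of the associated polytopes (Theorem 4.1). These include knapsack polytopes and transportation polytopes with a fixed number of rows.

**Optimality.** Under ETH, the square root cannot be improved for two-row tables, for knapsack polytopes, or for any $n$-fold structure whose blocks interact (Theorem 5.1). If the blocks do not interact, exact counting is easy. This gives a complete dichotomy (Corollary 5.2).

### 1.3 Organization

Section 2 formulates the problem. Section 3 constructs the estimator, Section 4 treats volumes, and Section 5 gives the lower bound. Section 6 is a discussion. All proofs are in Appendix A.

### 1.4 Notation

Logarithms are in base two, $0<\varepsilon\le1/2$, $[n]:=\{1,\dots,n\}$, and $\mathbb N:=\{0,1,\dots\}$. Time is measured in bit operations. Vector inequalities are coordinatewise. For a multi-index $\alpha$, write $|\alpha|:=\sum_f\alpha_f$, $\alpha!:=\prod_f\alpha_f!$, and $\binom y\alpha:=\prod_f\binom{y_f}{\alpha_f}$. The forward difference in coordinate $f$ is $\Delta_f$, and $\Delta^\alpha:=\prod_f\Delta_f^{\alpha_f}$.

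A *circuit* of an integer matrix is a nonzero integer vector in its kernel that has coprime entries and inclusion-minimal support.

## 2 Problem setup

**Assumption 2.1 (Fixed block structure).** The matrices $A\in\mathbb Z^{r\times t}$ and $B\in\mathbb Z^{s\times t}$ are fixed, with $s=0$ allowed. Implied constants may depend on them.

An instance lists integer vectors $b_0$ and $b_j,l_j,u_j$, $j\in[n]$, in binary, using $L\ge2$ bits. It defines
$$P:=\Big\{x=(x_1,\dots,x_n)\in(\mathbb R^t)^n:\ A\sum_jx_j=b_0,\quad Bx_j=b_j,\quad l_j\le x_j\le u_j\ \ (j\in[n])\Big\}$$
and $Z:=|P\cap\mathbb Z^{nt}|$. We call $x_j$ a *block*, and denote the matrix of the equations by $W_n$. The pair $(A,B)$ is *coupled* if $Av\ne0$ for some $v\in\ker B$.

**Example 2.1 (Tables).** For $m\times n$ tables, the blocks are the columns, $A=I_m$, and $B=(1,\dots,1)$. The vectors $l_j,u_j$ hold any cell bounds. For $m_1\times m_2\times n$ tables with all line sums prescribed, $A$ is the identity and $B$ computes the row and column sums of a slice. Other multiway tables with one long side are handled likewise.

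**Example 2.2 (Varying blocks).** Suppose each block takes its pair of matrices from a fixed finite list. Place the matrices $A$ side by side and the matrices $B$ along a diagonal, and fix the unused variables to zero. This covers a fixed number of equations with bounded coefficients and arbitrary bounds on the variables.

**Preliminaries: tight bounds and their relaxation.** If $P=\emptyset$, we return zero. Otherwise we delete redundant rows, so that $B$ has rank $s$. We assume $s<t$, since otherwise $P$ is a single point.

By linear programming, replace each $l_{je}$ by $\lfloor\min_Px_{je}\rfloor$ and each $u_{je}$ by $\lceil\max_Px_{je}\rceil$. This leaves $P$ unchanged and ensures that
$$\max_Px_{je}>u_{je}-1,\qquad\min_Px_{je}<l_{je}+1. \tag{2.1}$$
Define the *widths* $w_{je}:=u_{je}-l_{je}$ and the sets
$$X_j:=\{x_j\in\mathbb Z^t:Bx_j=b_j,\ l_j\le x_j\le u_j\}.$$
For a set $I$ of blocks, put $X_I:=\prod_{j\in I}X_j$.

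**Lemma 2.1.** *There is an explicit integer $\Gamma=O(n^{r+3})$ with the following property. Let $Q^+$ be the set of integer solutions of the equations that satisfy*
$$l_{je}-\lfloor w_{je}/\Gamma\rfloor\le x_{je}\le u_{je}+\lfloor w_{je}/\Gamma\rfloor\qquad\text{for all } j,e.$$
*Then $|Q^+|\le3Z$.*

This lemma is what makes our error bounds relative rather than additive.

## 3 High-accuracy counting under a fixed block structure

### 3.1 Few blocks and exact counting

We first consider systems that are small enough to be summed exactly.

**Proposition 3.1.** *Let $W$ be an integer matrix with $N$ columns and rows $W_a$, let $b$ be an integer vector, and let $u\in\{0,\dots,2^\ell-1\}^N$. For elements $\gamma_1,\dots,\gamma_N$ of a commutative ring, the sum*
$$\sum_{z\in\mathbb Z^N:\ Wz=b,\ 0\le z\le u}\ \prod_e\gamma_e^{z_e}$$
*can be computed with $O\big(\ell N4^N\prod_a(2\|W_a\|_1+1)\big)$ ring operations, each with polynomial-time bookkeeping. In particular, under Assumption 2.1, $Z$ can be computed exactly in time $2^{O(n)}L^{O(1)}$.*

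### 3.2 Many blocks and the general estimator

Fix an integer $K\ge1$. The construction has four steps.

**Step 1: coordinates.** A *basis* is a set $S\subseteq[t]$ of $s$ linearly independent columns of $B$. A *direction* is a pair $f=(S,e)$, where $S$ is a basis and $e\notin S$. Let $d$ be the number of directions.

Let $g_f\in\ker B$ be the unique vector that is supported in $S\cup\{e\}$ and has $e$-th entry one. Choose a positive integer $\delta$ such that every $v_f:=\delta g_f$ is integral, and put $H:=\max_f\|v_f\|_\infty$. The numbers $d,\delta,H$ are constants.

Give block $j$ a basis $S_j$ that maximizes $\sum_{e\in S}w_{je}$. We say that $j$ *owns* $f=(S,e)$ if $S_j=S$. In that case write $w_{jf}:=w_{je}$ and $z_{jf}:=x_{je}-l_{je}$.

If $e'\in S_j$ lies in the support of $v_f$, then exchanging $e'$ for $e$ gives another basis. By maximality,
$$w_{je'}\ge w_{jf}\qquad\text{for every $e'$ in the support of $v_f$.} \tag{3.1}$$
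Let $a_j$ be the rational solution of $Ba_j=b_j$ that agrees with $l_j$ outside $S_j$. Every $x_j\in X_j$ then satisfies
$$x_j=a_j+\sum_{f\text{ owned by }j}z_{jf}\,g_f .$$

**Step 2: wide blocks.** Go through the directions in any order. For each $f$, let $J_f$ consist of the $K+1$ not yet selected owners of $f$ with the largest $w_{jf}$. If fewer remain, take them all. Put $J:=\bigcup_fJ_f$ and $I:=[n]\setminus J$. Thus $|J|\le d(K+1)$. If $I=\emptyset$, we count exactly by Proposition 3.1.

Otherwise, let $\mathcal F$ be the set of directions owned by some block in $I$. For $f\in\mathcal F$ we have $|J_f|=K+1$, and
$$\omega_f:=\min_{j\in J_f}w_{jf}\ \ge\ w_{if}\qquad\text{for every owner $i\in I$ of $f$.} \tag{3.2}$$

**Step 3: the mesh.** Set
$$R:=6d\,2^K,\qquad M:=H\Gamma n(KR+1),\qquad h_f:=\max\{1,\lfloor\omega_f/M\rfloor\}.$$
For $i\in I$, $x_i\in X_i$, and $f$ owned by $i$, write uniquely
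$$z_{if}=\delta h_fq+\delta y_{if}+q',\qquad q\in\mathbb N,\quad0\le y_{if}<h_f,\quad0\le q'<\delta,$$
with integers $y_{if}$ and $q'$. The *coarse part* is $p_{if}:=\delta h_fq+q'$, and the *fine part* is $y_{if}$. Both are set to zero if $i$ does not own $f$.

Summing over $i\in I$ gives vectors $p=p(x_I)$ and $y=y(x_I)$ in $\mathbb N^{\mathcal F}$. With $a:=\sum_{i\in I}a_i$, they satisfy
$$\sum_{i\in I}x_i=a+\sum_{f\in\mathcal F}(p_fg_f+y_fv_f),\qquad y_f\le n(h_f-1). \tag{3.3}$$

**Step 4: the estimator.** For $p,y\in\mathbb N^{\mathcal F}$, let $F_p(y)$ be the number of $x_J\in X_J$ such that
$$A\Big(\sum_{j\in J}x_j+a+\sum_{f\in\mathcal F}(p_fg_f+y_fv_f)\Big)=b_0. \tag{3.4}$$
By (3.3),
$$Z=\sum_{x_I\in X_I}F_{p(x_I)}\big(y(x_I)\big). \tag{3.5}$$
We replace each $F_p$ by its Newton polynomial of degree less than $K$ at the origin. This gives the integer
$$\widehat Z:=\sum_p\sum_{|\alpha|<K}\mu_{p,\alpha}\,\Delta^\alpha F_p(0),\qquad\text{where}\quad\mu_{p,\alpha}:=\sum_{x_I\in X_I:\ p(x_I)=p}\binom{y(x_I)}{\alpha}. \tag{3.6}$$

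The main estimate says that differences of order $K$ are small in total, relative to $Z$.

**Lemma 3.2.** *Let $|\alpha|=K$, and suppose $h_f\ge2$ whenever $\alpha_f>0$. Then*
$$\sum_{x_I\in X_I}\ \max_{0\le y'\le y(x_I)}\big|\Delta^\alpha F_{p(x_I)}(y')\big|\ \le\ 3Z\prod_{f\in\mathcal F}\Big(\frac{2}{Rnh_f}\Big)^{\alpha_f}.$$

**Theorem 3.3.** *Let Assumption 2.1 hold. For every instance and every $K\ge1$,*
$$|\widehat Z-Z|\le2^{-K^2}Z,$$
*and $\widehat Z$ can be computed deterministically in time $2^{O(K)}L^{O(1)}$. Taking $K=\lceil\sqrt{\log(1/\varepsilon)}\rceil$ gives an $\varepsilon$-approximation in time $L^{O(1)}2^{O(\sqrt{\log(1/\varepsilon)})}$.*

**Remark 3.1 (Product form of the error).** For $K=1$, (3.6) is a rounded dynamic program with a first-order bias. The terms with $0<|\alpha|<K$ remove the lower-order biases and leave a product of $K$ small factors. Corrections that leave a product of errors are familiar from doubly robust and higher-order estimation (Robins et al., 2008). Here both the number of factors and the logarithm of the mesh size can be of order $K$ at cost $2^{O(K)}$. This is the source of the exponent $K^2$.

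**Remark 3.2 (Dependence on the input length).** The degree of the polynomial in $L$ depends on $(A,B)$, but not on $\varepsilon$. We have not optimized it. For constant $\varepsilon$, we claim no improvement over the schemes in Section 1.1.

## 4 Volumes of $n$-fold polytopes

Let $\Lambda:=\ker W_n\cap\mathbb Z^{nt}$ have rank $D$. Write $\operatorname{vol}(P)$ for the $D$-dimensional volume of $P$, normalized so that a fundamental cell of $\Lambda$ has volume one.

**Theorem 4.1.** *Let Assumption 2.1 hold. An $\varepsilon$-approximation of $\operatorname{vol}(P)$ can be computed deterministically in time $L^{O(1)}2^{O(\sqrt{\log(1/\varepsilon)})}$.*

**Example 4.1 (A cube cut by a halfspace).** Consider the knapsack polytope $\{x\in[0,1]^n:\sum_jc_jx_j\le T\}$, with integer data in binary. After reflecting coordinates and dropping zero coefficients, we may assume that all $c_j>0$, and that $T>0$. Its volume is $\operatorname{vol}(P)/\prod_jc_j$, where
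$$P=\Big\{x\in\prod_{j\le n}[0,c_j]\times[0,T]:\ \sum_{j\le n+1}x_j=T\Big\}.$$
This is an $(n+1)$-fold polytope with $A=(1)$ and $s=0$. Hence Theorem 4.1 applies, however large the $c_j$ are.

## 5 Optimality of the dependence on the accuracy

**Assumption 5.1 (ETH).** There is $c_0>0$ such that satisfiability of 3-CNF formulas with $\nu$ variables and clauses in total cannot be decided in time $2^{c_0\nu}\nu^{O(1)}$.

This is equivalent to the usual form of ETH, by the sparsification lemma of Impagliazzo et al. (2001). If it is assumed for bounded-error randomized algorithms, the lower bounds below hold for such algorithms too.

**Theorem 5.1.** *Let Assumption 5.1 hold. There is an absolute constant $c>0$ such that none of the following can be $\varepsilon$-approximated in time $L^{O(1)}2^{c\sqrt{\log(1/\varepsilon)}}$:*

- *(a) the number of two-row contingency tables;*
- *(b) the volume of a knapsack polytope;*
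- *(c) the number $Z$, for any fixed coupled pair $(A,B)$.*

Adding zero rows extends (a) to every fixed $m\ge2$.

**Corollary 5.2 (Dichotomy).** *Fix $(A,B)$. If the pair is not coupled, then $Z$ can be computed exactly in polynomial time. If it is coupled, then:*

- *(a) for every constant $C$, relative error $2^{-C\log^2L}$ is attainable in polynomial time;*
- *(b) under Assumption 5.1, relative error $2^{-\beta(L)}$ is not attainable in polynomial time, for any polynomial-time computable $\beta$ with $\beta(L)/\log^2L\to\infty$.*

**Remark 5.1 (Fixed coefficients are needed).** The number of $0/1$ solutions of a knapsack inequality is at most $2^n$, and two such counts decide Subset Sum. An algorithm with time $L^{O(1)}\varepsilon^{-o(1)}$ would therefore contradict ETH, through the Subset Sum instances in the proof of Theorem 5.1. Under ETH, the volume of a knapsack polytope is thus strictly easier to compute accurately than the number of its $0/1$ points.

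## 6 Discussion

We have determined, up to the constant in the exponent, how the cost of counting tables with few rows depends on the accuracy. The upper bound is unconditional and deterministic, and the lower bound assumes ETH. The square root appears on both sides for matching reasons. With $O(K)$ exactly counted blocks the algorithm obtains $K^2$ bits, while a hard instance with $\nu$ columns has a count of $O(\nu^2)$ bits.

Three questions remain. What is the best constant in the exponent? Can the degree of the polynomial in $L$ be made independent of $(A,B)$? Does the bound extend to a cube cut by several halfspaces with arbitrary coefficients?

## Appendix A. Proofs of main results

### A.1 Auxiliary lemmas

We use the conformal decomposition theorem of Rockafellar (1969). Every real vector $v$ in the kernel of an integer matrix with $N$ columns is a positive combination of at most $N$ circuits. Moreover, every nonzero entry of each of these circuits has the same sign as the corresponding entry of $v$.

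**Lemma A.1.** *There are positive integer constants $C_0$ and $G$ such that $W_n$ has at most $C_0n^{r+1}$ circuits, all with entries at most $G$ in absolute value.*

*Proof.* Suppose a circuit $\xi$ has at least $r+2$ nonzero blocks. For any $r+1$ of them, the vectors $A\xi_j\in\mathbb R^r$ satisfy a nontrivial relation $\sum_j\lambda_jA\xi_j=0$. The vector with blocks $\lambda_j\xi_j$ on these indices, and zero elsewhere, is a nonzero kernel vector with smaller support. This is a contradiction.

Hence every circuit has at most $r+1$ nonzero blocks. Up to inserting or deleting zero blocks, it is one of the finitely many circuits of the fixed matrix $W_{r+1}$. ∎

**Lemma A.2.** *For any $F:\mathbb N^{\mathcal F}\to\mathbb R$ and $y\in\mathbb N^{\mathcal F}$,*
$$\Big|F(y)-\sum_{|\alpha|<K}\binom y\alpha\Delta^\alpha F(0)\Big|\le\sum_{|\alpha|=K}\binom y\alpha\max_{0\le y'\le y}|\Delta^\alpha F(y')|.$$

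*Proof.* Let $N=|y|$, and let $T_1,\dots,T_N$ list each operator $\Delta_f$ exactly $y_f$ times. Then $F(y)=\prod_i(1+T_i)F(0)$. Expand the product, and group the subsets of size at least $K$ by their $K$ smallest elements. With $T^U:=\prod_{i\in U}T_i$, this gives
$$\prod_{i}(1+T_i)=\sum_{|U|<K}T^U+\sum_{|U|=K}T^U\prod_{i>\max U}(1+T_i).$$
Exactly $\binom y\alpha$ subsets $U$ contain $\alpha_f$ copies of $\Delta_f$ for every $f$. Each product over $i>\max U$ is a shift by some $y'$ with $0\le y'\le y$. ∎

### A.2 Proofs of the main statements

**Proof of Lemma 2.1.** We relax the bounds one unit at a time, and control each step by moving along a circuit. Put
$$\Gamma:=4(nt)^2GC_0n^{r+1}.$$
Only coordinates with $w:=w_{je}\ge\Gamma$ are relaxed.

Let $Q$ be the set of integer solutions for the current bounds, and let $Q'$ be the set after the lower bound of coordinate $(j,e)$ is decreased by one. Upper bounds are treated symmetrically.

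Every $x\in Q'\setminus Q$ has $x_{je}\le l_{je}-1$. By (2.1), some $x^*\in P$ has $x^*_{je}-x_{je}>w$. Decompose $x^*-x$ conformally. Some term $\lambda\xi$ satisfies $\lambda\xi_{je}>w/(nt)$. Thus $\xi_{je}\ge1$ and $\lambda>w/(ntG)\ge1$.

For each integer $1\le\tau\le\lambda$, the point $x+\tau\xi$ is integral and satisfies the equations. It lies coordinatewise between $x$ and $x^*$, and its $(j,e)$ coordinate exceeds that of $x$. Hence it belongs to $Q$. There are at least $w/(2ntG)$ such values of $\tau$.

All points of $Q'\setminus Q$ have the same $(j,e)$ coordinate. So the pair $(\xi,x+\tau\xi)$ determines $\tau$, and then $x$. It follows that
$$|Q'\setminus Q|\,\frac{w}{2ntG}\le C_0n^{r+1}|Q|,\qquad\text{and therefore}\qquad|Q'|\le\Big(1+\frac{\Gamma}{2ntw}\Big)|Q|.$$
Each coordinate undergoes at most $2w/\Gamma$ steps, which multiply the count by at most $\exp\{1/(nt)\}$. There are $nt$ coordinates, so $|Q^+|\le\exp(1)Z\le3Z$. ∎

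**Proof of Proposition 3.1.** We read the binary digits of all variables together, starting from the least significant. After $i$ digits, the state consists of the carry
$$\kappa:=\{W(z\bmod2^i)-(b\bmod2^i)\}/2^i,$$
and of one bit per variable recording whether $z_e\bmod2^i\le u_e\bmod2^i$. Residues are taken in $[0,2^i)$.

Assignments with a nonintegral carry cannot extend to a solution and are discarded. Since $|\kappa_a|<\|W_a\|_1+1$, there are at most $2^N\prod_a(2\|W_a\|_1+1)$ states.

If the next digits of $z$ and $b$ are $\zeta\in\{0,1\}^N$ and $\zeta'$, the new carry is $(\kappa+W\zeta-\zeta')/2$. The comparison bits are updated from $\zeta$ and the next digits of $u$. Give this transition the weight $\prod_e\gamma_e^{2^i\zeta_e}$, where the powers are obtained by repeated squaring.

The solutions correspond exactly to the paths of length $\ell$ that end with $\kappa=\lfloor b/2^\ell\rfloor$ and all comparison bits true. Dynamic programming sums the weights of these paths within the stated bound.

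For an $n$-fold instance, shift the lower bounds to zero and take $\gamma_e=1$. There are $nt$ variables, $ns$ rows of norm $O(1)$, and $r$ rows of norm $O(n)$. This gives time $2^{O(n)}L^{O(1)}$. ∎

**Proof of Lemma 3.2.** We first apply each of the $K$ differences to a different wide block. This leaves only configurations in which all $K$ of those blocks are at a boundary. We then show that such configurations are rare, by spreading each of them over many points of $Q^+$.

*Step 1: one difference per block.* For each $f\in\mathcal F$, choose a *spare* block $j_f\in J_f$ and a set $E_f\subseteq J_f\setminus\{j_f\}$ of size $\alpha_f$. This is possible because $|J_f|=K+1$. The sets $J_f$ are disjoint, so $E:=\bigcup_fE_f$ has $K$ elements. For $j\in E_f$, write $v^{(j)}:=v_f$.

Let $\chi_j$ be the indicator of the box $[l_j,u_j]$. Let $\mathcal A_p(y)$ be the set of integer vectors $x_J$ that satisfy (3.4) and $Bx_j=b_j$ for $j\in J$, with no bounds imposed. Then
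$$F_p(y)=\sum_{x_J\in\mathcal A_p(y)}\ \prod_{j\in J}\chi_j(x_j).$$

For $U\subseteq E$, define $y^U$ by $y^U_f:=y_f+|U\cap E_f|$. Subtracting $v^{(j)}$ from $x_j$ for every $j\in U$ is a bijection from $\mathcal A_p(y)$ to $\mathcal A_p(y^U)$, because each $v^{(j)}$ is an integer vector in $\ker B$. Since $\Delta^\alpha F_p(y)=\sum_{U\subseteq E}(-1)^{K-|U|}F_p(y^U)$, we obtain
$$\Delta^\alpha F_p(y)=\sum_{x_J\in\mathcal A_p(y)}\ \prod_{j\in E}\phi_j(x_j)\prod_{j\in J\setminus E}\chi_j(x_j), \tag{A.1}$$
where $\phi_j(x):=\chi_j(x-v^{(j)})-\chi_j(x)$.

A box meets every line in an interval. Hence $\phi_j\in\{-1,0,1\}$ is nonzero at no more than two points of any progression $x+\mathbb Zv^{(j)}$.

For each $x_I$, fix a maximizer $y'(x_I)$ in the statement of the lemma. Let $\Omega$ be the set of pairs $(x_I,x_J)$ with $x_I\in X_I$ and $x_J\in\mathcal A_{p(x_I)}(y'(x_I))$ for which the product in (A.1) is nonzero. The left side of the lemma is at most $|\Omega|$.

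*Step 2: spreading.* Put $\sigma_f:=Rnh_f$. Take $(x_I,x_J)\in\Omega$, and integers $0\le\tau_j<\sigma_f$ for $j\in E_f$. Define $\tilde x$ by
$$\tilde x_j:=x_j+\tau_jv_f\quad(j\in E_f),\qquad\tilde x_{j_f}:=x_{j_f}+\Big(y'_f(x_I)-y_f(x_I)-\sum_{j\in E_f}\tau_j\Big)v_f,$$
leaving all other blocks unchanged. This vector is integral and satisfies $B\tilde x_j=b_j$. By (3.3) and (3.4), it also satisfies $A\sum_j\tilde x_j=b_0$.

We check that $\tilde x\in Q^+$. Blocks outside $E$ start in their boxes. For $j\in E_f$, either $x_j$ or $x_j-v_f$ lies in the box.

If $h_f=1$, then $E_f=\emptyset$ and $y_f=y_f'=0$, so no block of $J_f$ moves.

If $h_f\ge2$, then $h_f\le\omega_f/M$. Each block of $J_f$ then differs from a point of its box by $\lambda v_f$, where $\lambda$ is an integer and
$$|\lambda|\le nh_f+K\sigma_f=nh_f(KR+1).$$
Only coordinates $e$ in the support of $v_f$ change. By (3.1) and (3.2), each changes by an integer of absolute value at most
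$$Hnh_f(KR+1)\le\omega_f/\Gamma\le w_{je}/\Gamma .$$
Thus $\tilde x\in Q^+$.

*Step 3: multiplicity.* The point $\tilde x$ determines $x_I$, and hence $y(x_I)$ and $y'(x_I)$. For $j\in E$, the block $x_j$ is one of at most two points of $\tilde x_j+\mathbb Zv^{(j)}$, and it determines $\tau_j$. These choices determine the spare blocks. So every point of $Q^+$ has at most $2^K$ preimages. By Lemma 2.1,
$$|\Omega|\prod_f\sigma_f^{\alpha_f}\le2^K|Q^+|\le2^K\cdot3Z,$$
which is the claim. ∎

**Proof of Theorem 3.3.** We bound the error first and the running time second. We may assume $I\ne\emptyset$.

*Error.* Apply Lemma A.2 to every term of (3.5). If $h_f=1$ and $\alpha_f>0$ for some $f$, then $\binom{y(x_I)}\alpha=0$. For every other $\alpha$, Lemma 3.2 applies, and $\binom{y(x_I)}\alpha\le\prod_f(nh_f)^{\alpha_f}/\alpha!$. By the multinomial theorem,
$$|\widehat Z-Z|\le3Z\sum_{|\alpha|=K}\frac{(2/R)^K}{\alpha!}\le3Z\,\frac{(2d/R)^K}{K!}=\frac{3\cdot3^{-K}}{K!}\,2^{-K^2}Z\le2^{-K^2}Z .$$

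*Number of coarse values.* The preprocessing and Steps 1 and 2 take polynomial time. By (3.2), the quotient $q$ in Step 3 is at most $\omega_f/h_f\le2M$. Hence any partial sum of the $p_{if}$ over blocks lies in an explicit set of at most $(2nM+1)n\delta$ values. Since $M=2^{O(K)}n^{O(1)}$ and $d$ is constant, only $2^{O(K)}n^{O(1)}$ vectors $p$ occur.

*Moments.* Work in the ring of integer polynomials in variables $T_f$, $f\in\mathcal F$, modulo the monomials of degree $K$. For $i\in I$ and a coarse part $p_i$, let
$$\Phi_{i,p_i}:=\sum_{x_i\in X_i\text{ with coarse part }p_i}\ \prod_f(1+T_f)^{y_{if}}.$$
For each $f=(S_i,e)$, substitute $x_{ie}=l_{ie}+p_{if}+\delta y_{if}$, with
$$0\le y_{if}\le\min\{h_f-1,\lfloor(w_{if}-p_{if})/\delta\rfloor\}.$$
The equations $Bx_i=b_i$ become a system of constant size with bounded coefficients. So Proposition 3.1 computes $\Phi_{i,p_i}$ with $L^{O(1)}$ ring operations.

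The moment $\mu_{p,\alpha}$ is the coefficient of $T^\alpha$ in
$$\sum_{(p_i):\ \sum_ip_i=p}\ \prod_{i\in I}\Phi_{i,p_i}.$$
We compute these sums by adding one block at a time to a table indexed by the partial sum of the $p_i$. Ring elements have at most $K^d$ coefficients, each of $(KL)^{O(1)}$ bits. The total time is $2^{O(K)}L^{O(1)}$.

*Differences.* The numbers $\Delta^\alpha F_p(0)$ with $|\alpha|<K$ are determined by the at most $K^d$ values $F_p(y)$ with $|y|<K$. Such a value is zero if (3.4), viewed as an equation for $A\sum_{j\in J}x_j$, has a nonintegral right side. Otherwise it counts the solutions of an instance with at most $d(K+1)$ blocks. Proposition 3.1 computes it in time $2^{O(K)}L^{O(1)}$. ∎

**Proof of Theorem 4.1.** We count the integer points of a large dilate of $P$. Linear programming decides whether $\dim P<D$, in which case the volume is zero. The case $D=0$ is trivial.

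In the remaining case we use standard size bounds for rational polyhedra and lattices (Schrijver, 1986, Chapters 5 and 10). For a constant $C$ and $\varrho:=2^{-L^C}$, the polytope $P$ contains a $D$-dimensional ball of radius $\varrho$ about some point $x^\circ$. Also, $\Lambda$ has a fundamental cell $\Pi$ within distance $1/\varrho$ of the origin.

Let $\theta$ be a positive multiple of the common denominator of a vertex of $P$. The integer points in the affine hull of $\theta P$ then form a coset of $\Lambda$. Let $Z_\theta$ be the number of integer points in $\theta P$, and put $\eta:=1/(\theta\varrho^2)$.

For $\eta<1$, the union of the cells $z+\Pi$ over these points lies between the dilates of $\theta P$ about $\theta x^\circ$ by the factors $1-\eta$ and $1+\eta$. Therefore
$$(1-\eta)^D\le\frac{Z_\theta}{\theta^D\operatorname{vol}(P)}\le(1+\eta)^D .$$
Choose $\theta$, with $L^{O(1)}+O(\log(1/\varepsilon))$ bits, so that $\eta\le\varepsilon/(8D)$. Approximate $Z_\theta$ to relative error $\varepsilon/4$ by Theorem 3.3, and divide by $\theta^D$. The result is an $\varepsilon$-approximation. The extra factors polynomial in $\log(1/\varepsilon)$ are absorbed in $2^{O(\sqrt{\log(1/\varepsilon)})}$. ∎

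**Proof of Theorem 5.1.** We show that polynomially many counts or volumes, each with $O(\nu^2)$ bits, decide a formula of size $\nu$.

The textbook reduction from 3-SAT to Subset Sum (Cormen et al., 2009, Section 34.5.5) gives $n\le2\nu$ positive integers $k_1,\dots,k_n$ and a target $k_0>0$, all with $O(\nu)$ bits. We may assume $k_0<U:=1+\sum_{j\ge1}k_j$. Put $c_j:=k_j+U$ and $c(S):=\sum_{j\in S}c_j$, and define
$$\Psi(\rho):=\sum_{S\subseteq[n]:\ c(S)=\rho}(-1)^{|S|}.$$
We have $c(S)=k_0+qU$ exactly when $|S|=q$ and $\sum_{j\in S}k_j=k_0$. So the terms of $\Psi(k_0+qU)$ all have the same sign. The formula is therefore satisfiable if and only if $\Psi(k_0+qU)\ne0$ for some $q\in[n]$.

(a) Let $N(\rho)$ count the two-row tables with column sums $c_j-1$ and first row sum $\rho$. Its generating function is $\prod_j(1-z^{c_j})/(1-z)^n$. Multiplying by $(1-z)^n$ gives
$$\Psi(\rho)=\sum_{i=0}^n(-1)^i\binom niN(\rho-i).$$

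(b) For an integer $T$, let $Y(T)$ be $n!$ times the volume of
$$\Big\{x\in\prod_j[0,(n+1)c_j]:\ \sum_jx_j\le T\Big\},$$
which is a rescaled knapsack polytope. Inclusion–exclusion gives
$$Y(T)=\sum_{S\subseteq[n]}(-1)^{|S|}\big(T-(n+1)c(S)\big)_+^n .$$
In particular, $Y(T)$ is an integer.

Let $\psi(T):=\sum_{i=0}^{n+1}(-1)^i\binom{n+1}i(T-i)_+^n$. Then $\psi(1)=1$, and $\psi(T)=0$ for $T\le0$. Also $\psi(T)=0$ for $T\ge n+1$, since there it is an $(n+1)$-st difference of a polynomial of degree $n$. Consequently,
$$\sum_{i=0}^{n+1}(-1)^i\binom{n+1}iY\big((n+1)\rho+1-i\big)=\sum_S(-1)^{|S|}\psi\big((n+1)(\rho-c(S))+1\big)=\Psi(\rho).$$

In both cases, $O(n^2)$ values of $N$ or $Y$ decide the formula. These values are nonnegative integers of size at most $n!\,(n+1)^n\prod_jc_j\le2^{C\nu^2-2}$, for an absolute integer constant $C$. With $\varepsilon=2^{-C\nu^2}$, rounding an $\varepsilon$-approximation recovers each of them exactly.

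An algorithm as in the theorem would thus decide the formula in time $\nu^{O(1)}2^{c\sqrt C\,\nu}$. This contradicts Assumption 5.1 for $c=c_0/\sqrt C$. For a randomized algorithm, take the median of $O(\log\nu)$ runs of each call.

(c) The circuits of $B$ span its kernel, so some circuit $v$ has $Av\ne0$. Put $b_j=0$ and $b_0=\rho Av$. Restrict each coordinate of $x_j$ to lie between $0$ and the corresponding coordinate of $(c_j-1)v$.

Since $v$ has minimal support and coprime entries, the admissible integer blocks are exactly $x_j=\tau_jv$ with $\tau_j\in\{0,\dots,c_j-1\}$. The linking equation becomes $\sum_j\tau_j=\rho$. Hence $Z=N(\rho)$, and the argument for (a) applies. ∎

**Proof of Corollary 5.2.** If the pair is not coupled, then $Ax_j$ is constant on $\{x_j:Bx_j=b_j\}$. So $Z=0$ if $P=\emptyset$, and $Z=\prod_j|X_j|$ otherwise. Proposition 3.1 computes each factor in polynomial time.

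For a coupled pair, (a) is Theorem 3.3 with $K=O(\log L)$. For (b), take the instances in the proof of Theorem 5.1(c), and append blocks fixed to zero until $\beta(L)\ge C\nu^2$. Since $\beta(L)/\log^2L\to\infty$, this happens with $L=2^{o(\nu)}$. A polynomial-time algorithm would then decide the formula in time $2^{o(\nu)}$. ∎
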